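\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{fact}{Fact}
\newtheorem{claim}{Claim}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Ent}{\mathbb{H}}
\newcommand{\MI}{\mathbb{I}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\cube}{\{0,1\}^n}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{The distance to uniform and the support size of a monotone distribution over the Boolean cube can be estimated with $2^{\Theta(\sqrt n)}$ samples}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A distribution over $\cube$ is \textbf{monotone} if its probability mass function is non-decreasing in every coordinate. Rubinfeld and Vasilyan showed that the distance of such a distribution to uniform, and the size of its support, can be estimated from $2^{n-\Omega(\sqrt n)}$ samples. We determine the sample complexity of both tasks: for every sufficiently small constant error it is $2^{\Theta(\sqrt n)}$. A second algorithm solves them in time $2^{O(\sqrt n\log n)}$.

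The sample bounds rest on a structural lemma that approximates every set of small influence, with small \emph{relative} error, by a member of one fixed small family. It implies that a density of total influence $I\ge\log n$ can be learned from $2^{O(I)}$ samples, however large its values are. It also implies that $2^{\Theta(t)}$ samples are necessary and sufficient to learn a monotone distribution on the points of Hamming weight at most $n/2+t$, for $\sqrt n\le t\le n/2$.

Finally, we determine the cost of tolerance in uniformity testing. Up to a polynomial factor, $2^{\Theta(\alpha\sqrt n)}$ samples are needed to tell whether a monotone distribution is $\alpha$-close to uniform or $1/2$-far from it.
\end{abstract}

\section{Introduction}

\subsection{Estimating properties of monotone distributions}

Two of the first things one asks about an unknown distribution are how far it is from uniform and how many elements it is supported on. Over a universe of size $N$, answering either question up to a small constant error takes $\Theta(N/\log N)$ samples \cite{VV11a,VV11b}, which is hardly better than learning the whole distribution. Structure can change this completely. For instance, a monotone distribution over a totally ordered set can be learned from $O(\log N)$ samples \cite{Bir87}. This paper is about monotonicity in high dimension.

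\begin{definition}
Write $x\preceq y$ if $x_i\le y_i$ for every $i$. A distribution $\rho$ over $\cube$ is \textbf{monotone} if $x\preceq y$ implies $\rho(x)\le\rho(y)$.
\end{definition}

Over the cube, monotonicity makes some tasks easy and leaves others hard. Testing whether $\rho$ is exactly uniform or $\epsilon$-far from uniform takes only $O(n/\epsilon^2)$ samples \cite{RS09,ACS10}. Estimating the entropy of $\rho$, and therefore learning $\rho$, takes $2^{\Omega(n)}$ samples \cite{RS09,RV20}.

Rubinfeld and Vasilyan \cite{RV20} took up the distance to uniform and the support size. They gave algorithms for both that use $2^{n-\Theta_\epsilon(\sqrt n)}$ samples. For the distance they also proved a lower bound of $2^{\Omega(n^{c})}$, for every constant $c<1/2$. To our knowledge these are the best bounds in the literature, so it was not known whether even $2^{0.99n}$ samples suffice. The question has come up elsewhere: Blanc, Lange, Malik and Tan \cite{BLMT23} name the cost of this estimation problem as a barrier and design their algorithm to avoid it. We show that the correct exponent is $\sqrt n$.

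Throughout, $n$ is sufficiently large, $0<\epsilon\le1/2$, and logarithms are in base $2$. Algorithms succeed with probability at least $2/3$ unless we say otherwise.

\subsubsection{Estimating distance to uniformity}

\begin{theorem}\label{thm:distance}
The total variation distance between an unknown monotone distribution over $\cube$ and the uniform distribution can be estimated to within $\epsilon$ from
\[
2^{O\left(\frac{\sqrt n}{\epsilon}\log^5\frac1\epsilon\right)}
\]
samples. It can also be estimated to within $\epsilon$ with $n^{O(\sqrt{n\log(1/\epsilon)}/\epsilon^2)}$ samples and running time.
\end{theorem}

\subsubsection{Estimating support size}

We make the usual assumption for this problem, with the terminology of \cite{RV20}.

\begin{definition}
A distribution over $\cube$ is \textbf{well-behaved} if all its non-zero probabilities are at least $2^{-n}$.
\end{definition}

\begin{theorem}\label{thm:support}
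The support size of an unknown well-behaved monotone distribution over $\cube$ can be estimated to within $\epsilon2^n$ with either of the bounds in Theorem~\ref{thm:distance}.
\end{theorem}

\begin{theorem}\label{thm:lower}
For $\epsilon\le1/2000$, each of the tasks in Theorems~\ref{thm:distance} and~\ref{thm:support} requires $2^{\Omega(\min\{n,\sqrt n/\epsilon\})}$ samples.
\end{theorem}

For every fixed small $\epsilon$, the sample complexity of both tasks is therefore $2^{\Theta(\sqrt n)}$. Two smaller gaps remain. The dependence of the exponent on $\epsilon$ is determined only up to a power of $\log(1/\epsilon)$. Also, our sample-optimal algorithms use exhaustive search, while the faster ones pay a factor $\log n$ in the exponent.

\subsection{Learning and tolerant testing}

Theorem~\ref{thm:distance} comes from a learning result. Although learning all of $\rho$ is exponentially hard, the hardness is confined to points of unusually large Hamming weight $|x|$. The next theorem gives the cost of learning up to any prescribed weight.

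\begin{theorem}\label{thm:level}
Let $t\ge\sqrt n$. From $2^{O((t/\epsilon)\log^4(1/\epsilon))}$ samples of a monotone distribution $\rho$ one can compute a function $\hat\rho$ such that, with probability at least $4/5$,
\[
\sum_{x:\,|x|\le n/2+t}|\rho(x)-\hat\rho(x)|\le\epsilon .
\]
Such a function can also be found, and evaluated at any point, with $n^{O(t/\epsilon^2)}$ samples and time. If $t\le n/2$ and $\epsilon<1/8$, the task requires $2^{\Omega(t)}$ samples.
\end{theorem}

We also interpolate between exact uniformity testing and distance estimation.

\begin{theorem}\label{thm:tolerant}
Let $0\le\alpha\le1/4$. Deciding whether a monotone distribution is $\alpha$-close to uniform or $1/2$-far from uniform can be done with $\poly(n)\cdot2^{O(\alpha\sqrt n)}$ samples. It requires $\Omega(2^{c\alpha\sqrt n})$ samples, where $c>0$ is an absolute constant.
\end{theorem}

Thus polynomially many samples suffice exactly when $\alpha=O(\log n/\sqrt n)$. The lower bound is the construction of \cite{RV20} with a general parameter, and our upper bound shows that this construction is optimal.

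\subsection{Technical overview}

\subsubsection{Structural results}

The algorithms of \cite{RV20} build on the DNF approximators of \cite{BHST14}. They estimate $\rho(x)$ from the samples that fall below $x$, and a typical $x$ has no such sample until exponentially many have been drawn. We use total influence instead.

Let $\mu$ be the uniform measure on $\cube$. Expectations over the cube, and norms, are taken with respect to $\mu$. The \textbf{density} of a distribution $\rho$ is $2^n\rho$. For $F:\cube\to\mathbb R$ put
\[
\Delta_iF(x)=\frac{F(x)-F(x\oplus e_i)}2,\qquad
\Inf(F)=\sum_{i=1}^n\|\Delta_iF\|_1=2^{-n}\sum_{\text{edges }xy}|F(x)-F(y)| .
\]
For densities this is the total influence used in \cite{BLMT23}. Our main lemma concerns sets.

\begin{lemma}[Main Structural Lemma]\label{lem:main}
Let $0<\eta\le1/2$ and $d\ge\max\{\log n,\log^2(1/\eta)\}$. There is a family $\mathcal A$ of subsets of $\cube$, with $\log|\mathcal A|\le2^{O(d\log^4(1/\eta))}$, such that every $A\subseteq\cube$ has some $\tilde A\in\mathcal A$ satisfying
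\[
\mu(A\triangle\tilde A)\le4\eta\,\mu(A)+\frac4d\,\Inf(\one_A).
\]
\end{lemma}

The bound has no additive constant, so it is meaningful for arbitrarily small sets and can be summed over the level sets of an unbounded density. This gives the first part of the following theorem, which does not assume monotonicity.

\begin{theorem}\label{thm:influence}
Let $I\ge\log n$, and suppose we are given samples from a distribution with density $g$. Each of the following algorithms succeeds with probability at least $9/10$.
\begin{enumerate}
\item[(a)] If $g$ is within $L_1$ distance $\beta$ of a density of influence at most $I$, then from $2^{O((I/\epsilon)\log^4(1/\epsilon))}$ samples one can find a density $\tilde g$ with $\|g-\tilde g\|_1\le3\beta+\epsilon$.
\item[(b)] If $\Inf(g)\le I$, then a density $\tilde g$ with $\|g-\tilde g\|_1\le\epsilon$ can be found, and evaluated at any point, with $n^{O(I/\epsilon^2)}$ samples and time.
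\end{enumerate}
\end{theorem}

We prove Lemma~\ref{lem:main} in two steps. First we superimpose about $1/\mu(A)$ random signed translates of $A$. This reduces the problem to covering \emph{bounded} functions of influence $d$. The standard tools for such a covering lose a logarithm in the exponent: counting low-degree coefficients gives $n^{O(d)}$ parameters \cite{BT96}, and Fourier concentration for Boolean functions gives $2^{O(d\log d)}$ \cite{KKLMS20}.

To avoid this loss we split the coordinates into two random halves, as in \cite{KKLMS20}, and view the function as a matrix. Roughly, if rows can be described with $2^j$ bits and columns with $2^l$ bits, then about $2^{j+l}$ bits describe the matrix. The proof reveals random columns until a random row and a random column are nearly independent, which is the pinning idea of \cite{Mon08,RT12}. Used at a single description length, this would double the error at each level of the recursion. We therefore track the \emph{sum} of the errors over all lengths $2^k$. This sum can afford to double, because the relevant range of $k$ doubles with it.

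\subsubsection{Algorithmic ideas}

\paragraph{Cutting off the high levels.}
A monotone density $f$ can have influence $\Omega(n)$. But if we discard samples with a probability that rises linearly between the weights $n/2+t$ and $n/2+2t$, what remains has influence $O(t)$. The distance to uniform equals $\E(1-f)_+$. The integrand is bounded, so a region of small uniform measure can be ignored even if it carries most of the mass of $\rho$.

\paragraph{Fitting sums of squares.}
The density stays large after the cutoff. For example, the uniform distribution on a subcube of codimension $\sqrt n$ has density $2^{\sqrt n}$. So the usual $L_2$ analysis of low-degree approximation gives nothing. On the other hand $\sqrt g$ always has unit norm, and it is close to a polynomial of degree $O(\Inf(g))$. Our faster algorithm fits a mixture of squares of such polynomials.

\section{Preliminaries}

Let $\chi_S(x)=(-1)^{\sum_{i\in S}x_i}$ and $F=\sum_S\widehat F(S)\chi_S$. For real $d>0$, let $F^{\le d}$ be the part of this sum with $|S|\le d$. An \textbf{$\eta$-cover} of a set of functions is a finite set that contains a function within distance $\eta$ of each of them. We write $\Ent$ and $\MI$ for entropy and mutual information, in bits.

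\begin{fact}[see \cite{OD14}]\label{fact:fourier}
For every $F$ we have $\Delta_iF=\sum_{S\ni i}\widehat F(S)\chi_S$, and hence $\|F-F^{\le d}\|_2^2\le\frac1d\sum_i\|\Delta_iF\|_2^2$. By hypercontractivity, $\|F^{\le d}\|_2^2\le3^d\|F\|_{4/3}^2$.
\end{fact}

The next fact is immediate from the definition of influence.

\begin{fact}\label{fact:inf}
$\Inf$ is a translation-invariant seminorm that vanishes on constants. It does not increase when a function is averaged over some coordinates or composed with a $1$-Lipschitz map. If $g\ge0$, then $\Inf(g)=\int_0^\infty\Inf(\one_{g>s})\,ds$.
\end{fact}

\begin{fact}[minimum distance estimate, {\cite[Chapter 6]{DL01}}]\label{fact:select}
Given densities $g_1,\dots,g_M$ and $O(\log(2M)/\epsilon^2)$ samples from a density $g$, one can select an index $j$ such that $\|g-g_j\|_1\le3\min_i\|g-g_i\|_1+\epsilon$ with probability at least $9/10$.
\end{fact}

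\section{Learning a monotone distribution up to a given level}

\begin{figure}[ht]
\hrule\medskip
\textbf{Algorithm for learning $\rho$ on the points of weight at most $n/2+t$.}
\begin{enumerate}
\item Let $\psi(x)=\min\{1,\max\{0,\,2-(|x|-n/2)/t\}\}$.
\item To produce a \emph{filtered sample}, draw $x\sim\rho$. Keep it with probability $\psi(x)$, and otherwise replace it by a uniformly random point.
\item From $O(1/\epsilon^2)$ draws, compute an estimate $\tilde\kappa$ of the probability $\kappa$ of a replacement.
\item Run either algorithm of Theorem~\ref{thm:influence} on filtered samples, with $I=6t$ and error $\epsilon/2$. Call the result $\tilde g$.
\item Output $\hat\rho=2^{-n}(\tilde g-\tilde\kappa)$.
\end{enumerate}
\hrule
\caption{The algorithm of Theorem~\ref{thm:level}.}\label{fig:learn}
\end{figure}

We first deduce the upper bounds of Theorem~\ref{thm:level} from Theorem~\ref{thm:influence}. The rest of the section proves Lemma~\ref{lem:main} and Theorem~\ref{thm:influence}.

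\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:level}]
We use the algorithm in Figure~\ref{fig:learn}. Let $f=2^n\rho$ and $g_0=f\psi$. Filtered samples have density $g=g_0+\kappa$. For an edge $x\prec y$, monotonicity gives
\[
g_0(x)-g_0(y)\le f(x)(\psi(x)-\psi(y))\le f(x)/t .
\]
Since $|z|=z+2(-z)_+$, it follows that
\[
\Inf(g)=\Inf(g_0)\le2^{-n}\sum_{\text{edges }x\prec y}\Big(g_0(y)-g_0(x)+\frac{2f(x)}t\Big)
\le\E\big[g_0(x)(2|x|-n)\big]+\frac{2n}t\le6t .
\]
In the last step we used that $\E g_0\le1$, that $g_0$ vanishes above weight $n/2+2t$, and that $t^2\ge n$.

So with probability at least $4/5$ we have both $\|g-\tilde g\|_1\le\epsilon/2$ and $|\kappa-\tilde\kappa|\le\epsilon/2$. The result follows because $f(x)=g(x)-\kappa$ whenever $|x|\le n/2+t$.
\end{proof}

\subsection{Main lemma}

We need the following covering bound, which is proved in Section~\ref{sec:cover}.

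\begin{lemma}\label{lem:cover}
Let $0<\eta\le1/2$ and $d\ge\log n$. With respect to the seminorm $\|F^{\le d}\|_2$, the functions $F:\cube\to[-1,1]$ with $\Inf(F)\le d$ have an $\eta$-cover $\mathcal C$ such that
\[
\log|\mathcal C|\le2^{O((d+\log^2(1/\eta))\log^4(1/\eta))}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Put $\emptyset$ in $\mathcal A$. It serves for every $A$ with $\Inf(\one_A)\ge d\mu(A)$.

Now fix one of the $2^n$ possible measures $p>0$, and consider the sets with $\mu(A)=p$ and $\Inf(\one_A)\le dp$. Let $\mathcal P$ be a maximal collection of them such that
\begin{equation}\label{eq:separated}
\|(\one_A-\one_{A'})^{\le d}\|_2^2>\eta p\qquad\text{for all distinct }A,A'\in\mathcal P .
\end{equation}
For each $A'\in\mathcal P$, put the set $\{x:\one_{A'}^{\le d}(x)>1/2\}$ in $\mathcal A$. By maximality and Fact~\ref{fact:fourier}, each set $A$ under consideration has an $A'\in\mathcal P$ with
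\[
\|\one_A-\one_{A'}^{\le d}\|_2^2\le\eta p+\Inf(\one_A)/d .
\]
Rounding at $1/2$ errs on a set of measure at most four times this quantity. It remains to bound $|\mathcal P|$.

Let $q=\lfloor1/p\rfloor$, so that $1/2\le qp\le1$, and let $m=24(n+1)$. For $c\le m$ and $j\le q$, choose independent uniform signs $\sigma_{cj}$ and points $z_{cj}\in\cube$. Define
\[
H_{A,c}(x)=\sum_{j=1}^q\sigma_{cj}\one_A(x\oplus z_{cj}),\qquad
\lambda_c(S)=\sum_{j=1}^q\sigma_{cj}\chi_S(z_{cj}).
\]
Then $\widehat{H_{A,c}}(S)=\lambda_c(S)\widehat{\one_A}(S)$ and $\Inf(H_{A,c})\le qdp\le d$. We claim that the signs and points can be fixed so that
\begin{enumerate}
\item[(i)] $\frac1m\sum_c\lambda_c(S)^2\ge q/2$ for every $S\subseteq[n]$, and
\item[(ii)] $\frac1m\sum_c\|H_{A,c}\|_4^4\le16$ for at least half of the sets $A\in\mathcal P$.
\end{enumerate}
Independent non-negative variables $Y_c$ satisfy $\Pr[\sum Y_c\le\sum\E Y_c-s]\le\exp(-s^2/(2\sum\E Y_c^2))$. Since $\E\lambda_c(S)^2=q$ and $\E\lambda_c(S)^4\le3q^2$, property (i) fails with probability at most $2^ne^{-m/24}<1/2$. For fixed $x$, the terms of $H_{A,c}(x)$ are independent and symmetric, so $\E H_{A,c}(x)^4\le qp+3(qp)^2\le4$. Hence with probability at least $1/2$, the average of $\|H_{A,c}\|_4^4$ over $A$ and $c$ is at most $8$. This implies (ii) and proves the claim.

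Let $B=20/\sqrt\eta$, and let $\mathcal C$ be the cover of radius $B^{-2}$ from Lemma~\ref{lem:cover}. Take $A$ as in (ii). Clip $H_{A,c}$ to $[-B,B]$ and divide by $B$. By Fact~\ref{fact:inf}, the result is within $B^{-2}$ of some $C_{A,c}\in\mathcal C$. Clipping moves a function $H$ by at most $\|H\|_4^2/B$ in $L_2$. Therefore
\[
\Big(\frac1m\sum_c\|(H_{A,c}-B\,C_{A,c})^{\le d}\|_2^2\Big)^{1/2}\le\frac4B+\frac1B=\frac{\sqrt\eta}4 .
\]
On the other hand, by (i) and \eqref{eq:separated}, distinct $A,A'\in\mathcal P$ satisfy
\[
\Big(\frac1m\sum_c\|(H_{A,c}-H_{A',c})^{\le d}\|_2^2\Big)^{1/2}>\sqrt{\frac{q\eta p}2}\ge\frac{\sqrt\eta}2 .
\]
So the sets in (ii) have distinct tuples $(C_{A,1},\dots,C_{A,m})$, and $|\mathcal P|\le2|\mathcal C|^m$. Summing over $p$ gives $|\mathcal A|\le1+2^{n+1}|\mathcal C|^m$. This is the required bound, because $n\le2^d$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:cover}}\label{sec:cover}

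We show that a \emph{random} function of small expected influence has a short approximate description. All random variables in this subsection take finitely many values.

\begin{definition}
Let $F:\cube\to[-1,1]$ be a random function. A \textbf{code} for $F$ is a random function $G:\cube\to[-1,1]$ of the form $G=\Gamma(F,\omega)$, where $\Gamma$ is a deterministic encoder and the \textbf{seed} $\omega$ is independent of $F$. The \textbf{rate} of the code is $\Ent(G\mid\omega)$. For integers $k\ge0$ put
\[
e_d(F,k)=\inf\big\{\E\|(F-G)^{\le d}\|_2^2\ :\ G\text{ is a code for $F$ of rate at most }2^k\big\}.
\]
\end{definition}

Note that $e_d(F,k)$ is non-increasing in $k$. In the three claims below, $d$ is a real number larger than a suitable absolute constant $d_*$, and
\[
r=\lceil d^{0.9}\rceil,\qquad d'=d/2+r,\qquad K=\lceil d^3\rceil,\qquad\zeta=2^{-d^{0.6}}.
\]
We first need a soft degree cutoff that does not increase the supremum norm too much.

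\begin{claim}\label{claim:cutoff}
There is a function $w:\{0,1,2,\dots\}\to[0,1]$ with the following properties.
\begin{enumerate}
\item[(a)] $w(i)\ge1-\zeta$ for $i\le d/2+r/4$, and $w(i)\le\zeta$ for $i>d'$.
\item[(b)] For every $L\subseteq[n]$, the linear operator $W_L:\chi_S\mapsto w(|S\cap L|)\chi_S$ satisfies $\|W_Lh\|_\infty\le3^r\|h\|_\infty$ for all $h$.
\end{enumerate}
\end{claim}

\begin{proof}
See Appendix~\ref{app:cutoff}.
\end{proof}

Given $F$, let $F'(x)=F(x_L,y_{\bar L})$, where $L\subseteq[n]$ and $y\in\cube$ are uniform and independent of each other and of $F$. Thus $F'$ is a random function on $\cube$, and $\E\,\Inf(F')=\frac12\E\,\Inf(F)$. The next claim is the heart of the proof.

\begin{claim}\label{claim:halving}
For every integer $a\ge0$,
\[
\sum_{k=2a}^Ke_d(F,k+17r)\le2\sum_{j=a}^Ke_{d'}(F',j)+O(K^2\zeta).
\]
\end{claim}

\begin{proof}
We may assume $2a\le K$. For $a\le j\le K$, fix a code $\Gamma_j(F',\omega_j)$ of rate at most $2^j$ and error at most $e_{d'}(F',j)+\zeta$. The seed $\omega$ of our codes for $F$ consists of a uniform set $L$, all the $\omega_j$, and a long enough list of independent uniform points of the cube. For a random function $h$ determined by $(F,\omega)$, write $\|h\|^2=\E\|h\|_2^2$, and let $\langle\cdot,\cdot\rangle$ be the corresponding inner product.

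\paragraph{Rows and columns.}
Write $x=(u,v)$ with $u=x_L$ and $v=x_{\bar L}$. For each $v$, regard the row $F(\cdot,v)$ as a function on $\cube$, apply $\Gamma_j(\cdot,\omega_j)$ to it, and average the result over the coordinates outside $L$. Call the outcome $A_j(\cdot,v)$. The averaging only deletes Fourier coefficients at which the row vanishes, so it does not increase the error. Exchanging the roles of $L$ and $\bar L$, encode each column $F(u,\cdot)$ with $\Gamma_l$ to obtain $B_l(u,\cdot)$.

The operator $W_L$ acts on each row separately, and $W_{\bar L}$ acts on each column separately. Both are contractions in $L_2$. Put $W=W_LW_{\bar L}$. A random row and a random column are each distributed as $F'$. So Claim~\ref{claim:cutoff}(a) gives
\begin{equation}\label{eq:rowerror}
\|W(F-A_j)\|^2\le e_{d'}(F',j)+5\zeta,\qquad\|W(F-B_l)\|^2\le e_{d'}(F',l)+5\zeta .
\end{equation}
Now let $x=(u,v)$ be uniform and independent of $(F,\omega)$, and put $\mathbf a_j=A_j(\cdot,v)$ and $\mathbf b_l=B_l(u,\cdot)$. Conditioning does not increase entropy, so
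\[
\Ent(\mathbf a_j\mid\omega,x)\le2^j,\qquad\Ent(\mathbf b_l\mid\omega,x)\le2^l .
\]

\paragraph{Making rows and columns nearly independent.}
Let $\delta=2^{-16r}$. We construct messages $Z_{2a},\dots,Z_K$, each a function of $(F,\omega)$ and each extending the previous one, such that
\begin{equation}\label{eq:pinned}
\MI(\mathbf a_j;\mathbf b_l\mid Z_k,\omega,x)\le\delta\qquad\text{whenever $j,l\ge a$ and }j+l\le k .
\end{equation}
Start from the empty message $Z$. In stage $k$, as long as $Z$ violates \eqref{eq:pinned} for some pair $(j,l)$, take the next unused point $(u',v')$ of the seed and append $B_l(u',\cdot)$ to $Z$. When no violation is left, set $Z_k=Z$. The sequence of pairs depends only on the distributions involved, so it is deterministic.

Consider one step. Before it, $Z$ depends on neither $u$ nor $u'$, so these two play symmetric roles. Hence
\[
\Ent(\mathbf a_j\mid Z,B_l(u',\cdot),\omega,x)=\Ent(\mathbf a_j\mid Z,\mathbf b_l,\omega,x)<\Ent(\mathbf a_j\mid Z,\omega,x)-\delta .
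\]
The quantity $\Ent(\mathbf a_j\mid Z,\omega,x)$ lies in $[0,2^j]$ and never increases. So at most $2^j/\delta$ steps in total have first index $j$. Up to stage $k$, each of them adds at most $2^l\le2^{k-j}$ to $\Ent(Z\mid\omega)$. Therefore
\begin{equation}\label{eq:rate}
\Ent(Z_k\mid\omega)\le(k+1)2^k/\delta\le2^{k+17r}.
\end{equation}

\paragraph{Approximate orthogonality.}
Let $P_k$ be conditional expectation given $(Z_k,\omega)$, applied at each point of the cube, and let $P_{K+1}$ be the identity. The operators $D_k=P_{k+1}-P_k$, for $2a\le k\le K$, are mutually orthogonal projections. The operators $W_L$ and $W_{\bar L}$ are self-adjoint and commute with each other. They also commute with every $P_k$, because they are determined by $\omega$. Thus
\[
\langle D_kWA_j,\,D_kWB_l\rangle=\langle D_k\phi,\,D_k\phi'\rangle,\qquad\text{where }\phi=W_L^2A_j,\quad\phi'=W_{\bar L}^2B_l .
\]
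Given $(\omega,x)$, the value $\phi(x)$ is a function of $\mathbf a_j$ and the value $\phi'(x)$ is a function of $\mathbf b_l$. Both are at most $9^r$ in absolute value, by Claim~\ref{claim:cutoff}(b). For $j+l\le i\le K$, the inequalities of Pinsker and Jensen together with \eqref{eq:pinned} give
\[
\big|\langle\phi-P_i\phi,\,\phi'-P_i\phi'\rangle\big|
=\big|\E\,\mathrm{Cov}(\phi(x),\phi'(x)\mid Z_i,\omega,x)\big|\le2\cdot81^r\sqrt\delta\le2\zeta .
\]
For $i=K+1$ this inner product is zero. Its value at $i=k$ minus its value at $i=k+1$ is $\langle D_k\phi,D_k\phi'\rangle$. Hence
\begin{equation}\label{eq:orthogonal}
|\langle D_kWA_j,\,D_kWB_l\rangle|\le4\zeta\qquad\text{when }j+l=k .
\end{equation}

\paragraph{Summing over all rates.}
Any three vectors satisfy $\|z\|^2\le\|z-p\|^2+\|z-q\|^2+2\langle p,q\rangle$, since the difference of the two sides is $\|z-p-q\|^2$. For $j+l=k$, this and \eqref{eq:orthogonal} give
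\[
\|D_kWF\|^2\le\|D_kW(F-A_j)\|^2+\|D_kW(F-B_l)\|^2+8\zeta .
\]
Sum over all $j,l\ge a$ with $j+l\le K$. The left side becomes
\[
\sum_{k=2a}^K(k-2a+1)\|D_kWF\|^2=\sum_{k=2a}^K\|W(F-P_kF)\|^2 .
\]
On the right, the terms containing a fixed $A_j$ involve distinct projections $D_k$, so they add up to at most $\|W(F-A_j)\|^2$. The same holds for each $B_l$. By \eqref{eq:rowerror},
\begin{equation}\label{eq:summed}
\sum_{k=2a}^K\|W(F-P_kF)\|^2\le2\sum_{j=a}^Ke_{d'}(F',j)+O(K^2\zeta).
\end{equation}

\paragraph{Removing the cutoff.}
The operator $W$ multiplies $\chi_S$ by $m_S=w(|S\cap L|)\,w(|S\setminus L|)$. Suppose $|S|\le d$. By Hoeffding's inequality, both arguments of $w$ are at most $d/2+r/4$, except with probability $2e^{-r^2/(8d)}\le\zeta$. So $\E[1-m_S^2]\le5\zeta$.

Since $F$ is independent of $\omega$, the coefficient of $F-P_kF$ at $S$ has second moment at most $\E\widehat F(S)^2$ conditionally on every value of $\omega$. These bounds sum to at most $1$, and $m_S$ is determined by $\omega$. Consequently
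\[
\E\|(F-P_kF)^{\le d}\|_2^2\le\|W(F-P_kF)\|^2+5\zeta .
\]
By \eqref{eq:rate}, $P_kF$ is a code for $F$ of rate at most $2^{k+17r}$. The claim now follows from \eqref{eq:summed}.
\end{proof}

To iterate, we must reduce the number of variables along with the degree. We do this by the argument behind Friedgut's junta theorem \cite{Fri98}. Call a random function $F:\cube\to[-1,1]$ \textbf{$d$-admissible} if $n\le2^{9d}$ and $\E\,\Inf(F)\le d$. Let
\[
\Psi(d,a)=\sup\ \sum_{k\ge a}e_d(F,k),
\]
where the supremum is over all $d$-admissible $F$, in any number of variables.

\begin{claim}\label{claim:recursion}
We have $\Psi(d,K)\le\zeta$. Moreover, for every integer $a\ge10d'$,
\[
\Psi(d,\,2a+2+17r)\le2\Psi(d',a)+2^{-\sqrt d}.
\]
\end{claim}

\begin{proof}
Let $F$ be $d$-admissible. The function $F^{\le d}$ lies in the unit ball of a space of dimension $m\le(n+1)^d\le2^{10d^2}$. Take a maximal set of values of $F$ that is $2^{-k}$-separated in our seminorm. By comparing volumes, its size is at most $(1+2^{k+1})^m$, which is at most $2^{2^k}$ for $k\ge K$. Encoding $F$ by the nearest member shows that $e_d(F,k)\le4^{-k}$ for $k\ge K$. This proves the first statement.

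For the second, let $n'=\lfloor2^{9d'}\rfloor$. Let $J$ consist of the $\min\{n,n'\}$ coordinates with the largest values of $\|\Delta_iF'\|_1$, with ties broken by index. Average $F'$ over the coordinates outside $J$ and renumber the remaining ones. The resulting random function $F''$ is $d'$-admissible.

Let $\xi=\sum_{|S|\le d',\,S\not\subseteq J}\widehat{F'}(S)^2$ be the low-degree weight that is lost. We have $|\Delta_iF'|\le1$, and $\|\Delta_iF'\|_1\le\Inf(F')/n'$ for $i\notin J$. So Fact~\ref{fact:fourier} gives
\[
\xi\le\sum_{i\notin J}\|(\Delta_iF')^{\le d'}\|_2^2\le3^{d'}\sum_{i\notin J}\|\Delta_iF'\|_1^{3/2}\le\frac{3^{d'}\,\Inf(F')^{3/2}}{\sqrt{n'}} .
\]
Also $\xi\le1$. Hence $\E\xi\le\E\xi^{2/3}\le3^{2d'/3}d'/(n')^{1/3}\le2^{-d'}$.

A code for $F''$ becomes a code for $F'$ once we specify $J$. This adds $\E\xi$ to the error and at most $n'\log n\le2^{10d'}$ to the rate. Therefore
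\[
e_{d'}(F',j+1)\le e_{d'}(F'',j)+2^{-d'}\qquad\text{for all }j\ge a .
\]
Apply Claim~\ref{claim:halving} with $a+1$ in place of $a$. The terms $e_d(F,k)$ that it does not reach have $k>K$, so the first statement covers them. We obtain
\[
\sum_{k\ge2a+2+17r}e_d(F,k)\le2\Psi(d',a)+2K2^{-d'}+O(K^2\zeta)+\zeta\le2\Psi(d',a)+2^{-\sqrt d}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
Let $b=C\log^2(1/\eta)$ for a large constant $C\ge2d_*$. Increasing $d$ enlarges both the class and the seminorm, so we may replace $d$ by $\max\{d,b\}$.

Define $d_0=d$, $r_i=\lceil d_i^{0.9}\rceil$ and $d_{i+1}=d_i/2+r_i$, and stop at the first $m$ with $d_m\le b$. We have $d_i/2\le d_{i+1}\le0.6d_i$, and in particular $d_m\ge b/2\ge d_*$. The geometric decay gives $\sum_{i<m}r_i/d_i=O(1)$. Hence
\[
2^id_i=d\prod_{j<i}(1+2r_j/d_j)=O(d)\qquad\text{for all }i\le m .
\]
Put $a_m=\lceil d_m^3\rceil$ and $a_i=2a_{i+1}+2+17r_i$. By downward induction $a_i\ge10d_i$, and
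\[
a_0=2^ma_m+\sum_{i<m}2^i(2+17r_i)=O(db^2).
\]
Applying Claim~\ref{claim:recursion} at each scale gives, for $C$ large enough,
\[
\Psi(d,a_0)\le\sum_{i\le m}2^i\,2^{-\sqrt{d_i}}\le O(d)\cdot2^{-\sqrt{b/2}}\le\frac{d\eta^2}{16}.
\]
Since $e_d(F,k)$ is non-increasing, every $d$-admissible $F$ satisfies $e_d(F,k_0)\le\eta^2/16$, where $k_0=a_0+\lceil d\rceil=O(db^2)$.

Let $\mathcal C$ be a maximal subset of the class whose pairwise distances exceed $\eta$. It is an $\eta$-cover. Let $F$ be uniform on $\mathcal C$, and let $G$ be a code for $F$ of rate at most $2^{k_0}$ and error at most $\eta^2/8$. With probability at least $1/2$, $G$ is within $\eta/2$ of $F$, and then $F$ is the member of $\mathcal C$ nearest to $G$. Fano's inequality gives
\[
\tfrac12\log|\mathcal C|-1\le\MI(F;G,\omega)=\MI(F;G\mid\omega)\le2^{k_0}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:influence}}

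\begin{proof}[Proof of part (a)]
Let $\mathcal A$ be given by Lemma~\ref{lem:main} with $\eta=\epsilon$ and $d=2I/\epsilon$. Let $s_j=\epsilon(1+\epsilon)^j$, and let $m$ be the least integer with $s_m\ge2^n$. Then $m\le2^{O(d)}$.

Take any density $f$ with $\Inf(f)\le I$, and note that $f\le2^n$. For each $0\le j<m$, choose $\tau_j\in[s_j,s_{j+1})$ that minimizes the influence of $A_j=\{f>\tau_j\}$. Put $f_1=\sum_j(s_{j+1}-s_j)\one_{A_j}$.

If $f(x)\le s_0$, then $f_1(x)=0$. If $s_j<f(x)\le s_{j+1}$, then $s_j\le f_1(x)+s_0\le s_{j+1}$. So $|f-f_1|\le\epsilon+\epsilon f$ everywhere, which gives $\|f-f_1\|_1\le2\epsilon$ and $\E f_1\le2$. By Fact~\ref{fact:inf}, $\sum_j(s_{j+1}-s_j)\Inf(\one_{A_j})\le I$.

Replace each $A_j$ by its approximation in $\mathcal A$. This moves $f_1$ by at most $4\epsilon\,\E f_1+4I/d\le10\epsilon$ in $L_1$. Thus the densities of influence at most $I$ have a $12\epsilon$-cover of size at most $|\mathcal A|^m$. They therefore have a $24\epsilon$-cover of at most this size that consists of densities. Apply Fact~\ref{fact:select} to it and rescale $\epsilon$.
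\end{proof}

For part (b) we combine sum-of-squares density models (see \cite{RC21}, and \cite{PSD26} for a recent use with Gaussian mixtures) with greedy likelihood steps in the style of Li and Barron \cite{LB99}.

\begin{figure}[ht]
\hrule\medskip
\textbf{Algorithm for learning a density $g$ of influence at most $I$.}
\begin{enumerate}
\item Let $\gamma=\epsilon^2/25$, $D=I/\gamma$ and $\Phi(x)=(\chi_S(x))_{|S|\le D}\in\mathbb R^m$. For a unit vector $v$, let $p_v=(v\cdot\Phi)^2$. Set $\tau=\gamma^3/m^2$ and $h\equiv1$.
\item From fresh samples, compute a symmetric matrix $\tilde M$ within $\gamma$ in operator norm of $M=\E[g\,\Phi\Phi^{\top}/h]$.
\item Find a unit vector $v$ with $v^{\top}\tilde Mv\ge\lambda_{\max}(\tilde M)-\gamma$. If $v^{\top}\tilde Mv\le1+5\gamma$, output $h$.
\item Otherwise let $q=\gamma+(1-\gamma)p_v$, replace $h$ by $(1-\tau)h+\tau q$, and return to step 2.
\end{enumerate}
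\hrule
\caption{The algorithm of Theorem~\ref{thm:influence}(b).}\label{fig:fast}
\end{figure}

\begin{proof}[Proof of part (b)]
We use the algorithm in Figure~\ref{fig:fast}. Each $p_v$ is a density bounded by $m$, so $h$ is always a density with $\gamma\le h\le m$. Assume for now that all the estimates in step 2 are accurate.

Whenever step 4 is reached, $\E[gq/h]\ge(1-\gamma)(1+4\gamma)\ge1+2\gamma$ and $|q/h-1|\le m/\gamma$. Since $\ln(1+z)\ge z-z^2$ for $z\ge-1/2$, the step increases $\E[g\ln h]$ by at least $2\tau\gamma-\tau^2m^2/\gamma^2=\tau\gamma$. This quantity starts at $0$ and never exceeds $\ln m$. So there are at most $1+\ln m/(\tau\gamma)$ rounds, and we abort if that number is exceeded.

By Hoeffding's inequality applied to each entry, $\poly(m/\gamma)$ samples per round make all the estimates accurate with probability at least $9/10$. The total cost is $\poly(nm/\gamma)=n^{O(I/\epsilon^2)}$.

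It remains to show that the output is close to $g$. From $(\sqrt a-\sqrt b)^2\le|a-b|$ we get $\sum_i\|\Delta_i\sqrt g\|_2^2\le I$. By Fact~\ref{fact:fourier}, $\|(\sqrt g)^{\le D}\|_2\ge1-\gamma$. Let $v^*$ be the normalized coefficient vector of $(\sqrt g)^{\le D}$, and let $y=\sqrt{g\,p_{v^*}}$. Then $\E y\ge1-\gamma$, and by Cauchy--Schwarz
\[
\|g-y\|_1\le\|\sqrt g-\sqrt{p_{v^*}}\|_2\le\sqrt{2\gamma}.
\]
When the algorithm stops, $\E[y^2/h]\le\lambda_{\max}(M)\le1+7\gamma$. By Cauchy--Schwarz again,
\[
\|y-h\|_1^2\le\E\frac{(y-h)^2}h=\E\frac{y^2}h-2\E y+1\le9\gamma .
\]
Hence $\|g-h\|_1\le5\sqrt\gamma=\epsilon$.
\end{proof}

\section{Estimating the distance to uniform}

\begin{proof}[Proof of Theorem~\ref{thm:distance}]
Let $f=2^n\rho$ and $\varphi(s)=\min\{1,(1-s)_+\}$. Then $\dtv(\rho,\mu)=\E\varphi(f)$, and $\varphi$ is $1$-Lipschitz with values in $[0,1]$.

Let $t=\sqrt{n\log(3/\epsilon)}$ and $Q=\{x:|x|\le n/2+t\}$. By Hoeffding's inequality, $\mu(Q)\ge1-\epsilon/3$. Run either algorithm of Theorem~\ref{thm:level} with error $\epsilon/3$. If it succeeds, then
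\[
\big|\E\varphi(f)-\E[\one_Q\,\varphi(2^n\hat\rho)]\big|\le2\epsilon/3 .
\]
Finally, estimate $\E[\one_Q\,\varphi(2^n\hat\rho)]$ to within $\epsilon/3$, with probability at least $9/10$, by evaluating $\hat\rho$ at $O(1/\epsilon^2)$ uniform points.
\end{proof}

For Theorem~\ref{thm:tolerant} the cutoff $\psi$ is too expensive, since it creates influence of order $\sqrt n$ by itself. We replace it by a projection onto a single level.

\begin{claim}\label{claim:project}
There is a constant $\alpha_0>0$ such that the following holds for $\alpha\le\alpha_0$. Let $\rho$ be monotone, and suppose that the laws of $|x|$ under $\rho$ and under $\mu$ are within total variation distance $2\alpha$. Then $f=2^n\rho$ is within $L_1$ distance $O(\alpha)$ of a density of influence $O(\alpha\sqrt n)$.
\end{claim}

\begin{proof}
Let $m_k$ be the average of $f$ over the points of weight $k$. The sequence $m_k$ is non-decreasing, and $\E|m_{|x|}-1|\le4\alpha$. For $n/2\le h\le n/2+\sqrt n$, both $\mu(|x|\le h)$ and $\mu(|x|\ge h)$ are $\Omega(1)$, so $|m_h-1|=O(\alpha)$. Hence some $h$ in this range has $m_{h+1}-m_h=O(\alpha/\sqrt n)$.

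Let $\pi(x)$ be a uniformly random point of weight $h$ that is comparable with $x$, and put $g(x)=\E f(\pi(x))$. On each level, $f-g$ has constant sign and $g$ has average $m_h$. Thus $\|f-g\|_1=\E|m_{|x|}-m_h|=O(\alpha)$.

Identify points with sets, and consider an edge $x\prec y=x\cup\{i\}$. If $|x|\ge h$, we can generate $\pi(x)$ from $\pi(y)$ as follows: when $i\in\pi(y)$, exchange $i$ for a random element of $x\setminus\pi(y)$. If $|y|\le h$, do the same with complements, generating $\pi(y)$ from $\pi(x)$. This coupling respects permutations of the coordinates.

Therefore, for a uniformly random edge and conditionally on $\pi(x)\ne\pi(y)$, these two points form a uniformly random pair of weight $h$ at distance $2$. Their union $z$ is uniform on level $h+1$. By monotonicity,
\[
|f(\pi(x))-f(\pi(y))|\le2f(z)-f(\pi(x))-f(\pi(y)).
\]
So $|g(x)-g(y)|$ has average at most $2(m_{h+1}-m_h)$ over the edges, which gives $\Inf(g)=O(\alpha\sqrt n)$. The density $g/m_h$ has the required properties.
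\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:tolerant}]
If $\alpha$ exceeds a small absolute constant, use Theorem~\ref{thm:distance} with $\epsilon=1/10$. Otherwise we may assume $\alpha\ge\log n/\sqrt n$, since raising $\alpha$ to this value costs only a factor $\poly(n)$.

Using $O(n/\alpha^2)$ samples, estimate to within $\alpha/2$ the distance between the laws of $|x|$ under $\rho$ and under $\mu$. Reject if the estimate exceeds $3\alpha/2$. With probability at least $9/10$, an $\alpha$-close distribution passes this step, and a distribution that violates the hypothesis of Claim~\ref{claim:project} fails it.

Next, run the algorithm of Theorem~\ref{thm:influence}(a) with $I=O(\alpha\sqrt n)$ and $\epsilon=1/10$. Under the hypothesis of the claim, it learns $\rho$ to total variation distance $O(\alpha)+1/20\le1/10$. Accept if the learned distribution is within $1/4$ of uniform, and reject otherwise.
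\end{proof}

\section{Estimating the support size}

\begin{proof}[Proof of Theorem~\ref{thm:support}]
The density $f$ of a well-behaved distribution takes no value in $(0,1)$. Therefore
\begin{equation}\label{eq:support}
\dtv(\rho,\mu)=\E(1-f)_+=1-2^{-n}|\mathrm{supp}(\rho)|,
\end{equation}
and Theorem~\ref{thm:distance} applies.
\end{proof}

\section{Lower bounds}

\subsection{Support size and distance to uniform}

We use a Poisson version of Talagrand's random DNF \cite{Tal96}, confined to a band of levels as in Black's lower bound for sample-based monotonicity testing \cite{Bla24}. Both of our hard cases must be monotone, so we compare the random function with its own mean.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By \eqref{eq:support} it suffices to treat the support size. Put
\[
h=\lfloor n/2\rfloor+1,\qquad\ell=\lceil100\epsilon\sqrt n\rceil,\qquad w=\lfloor n/(6\ell)\rfloor,\qquad V=\{x:h\le|x|<h+\ell\}.
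\]
Since $\ell\le\sqrt n/10$, we have $w\ge\sqrt n$, $\mu(V)\ge\ell/(2\sqrt n)$ and $\mu(|x|\ge h+\ell)\ge1/3$.

For each point $T$ of weight $w$, let $N_T$ be an independent Poisson variable of mean $1/\binom hw$. Let $F=0$ on the levels below $V$ and $F=1$ on the levels above $V$. For $x\in V$, let $F(x)=1$ if some $T\preceq x$ has $N_T>0$, and let $F(x)=0$ otherwise. Let $\bar F$ be the pointwise expectation of $F$. On $V$ it equals $1-e^{-\lambda(x)}$, where
\[
1\le\lambda(x)=\binom{|x|}w\Big/\binom hw\le(1+3\ell/n)^w\le2 .
\]
Both $F$ and $\bar F$ are monotone. Their averages over the cube lie in $[1/3,1/2]$, and their non-zero values exceed $1/2$. So the distributions $\rho_F\propto F$ and $\bar\rho\propto\bar F$ are monotone and well-behaved. Their support sizes differ by $2^nY$, where $Y=\mu\{x\in V:F(x)=0\}$, and $\E Y\ge e^{-2}\mu(V)$.

Take independent uniform points $x_1,\dots,x_M$. We compare two ways of labeling them: by the values $F(x_i)$ of one random $F$, and by independent bits of means $\bar F(x_i)$. The second labeling is obtained from the first if, for each $T$ lying below two or more of the points, each of those points uses its own fresh copy of $N_T$. The labelings agree unless one of these variables or copies is non-zero. Hence the total variation distance between the two labeled samples is at most
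\begin{equation}\label{eq:coupling}
2M^2\,4^{-w}\binom nw\Big/\binom hw\le2M^2(3/4)^w .
\end{equation}
Taking $M=2$ shows that $\mathrm{Var}(Y)\le8(3/4)^w$. By Chebyshev's inequality, $Y\ge\frac12\E Y>2\epsilon$ with probability $1-o(1)$.

Suppose an estimator uses $N$ samples, and take $M=300N$. By Markov's inequality for the waiting time, at least $N$ points get the label $1$, except with probability $1/100$. Points labeled $1$ are independent samples from $\rho_F$ under the first labeling, and from $\bar\rho$ under the second. Give the first $N$ of them to the estimator, and test whether its answer is within $\epsilon2^n$ of $|\mathrm{supp}(\bar\rho)|$. This distinguishes the two labelings with advantage at least $1/3-2/100-o(1)$. By \eqref{eq:coupling}, $N=\Omega((4/3)^{w/2})$. Finally, $w=\Omega(\min\{n,\sqrt n/\epsilon\})$.
\end{proof}

\subsection{Tolerant testing and learning}

The remaining two bounds use the subcube mixtures of \cite{RS09,RV20}. For $|T|=w$, let $S_T$ be the uniform distribution on $\{x:x\succeq T\}$. Let $\nu_w$ be the average of all the $S_T$, and let $\nu_{w,M}$ be the average of $M$ of them, chosen independently at random. All these distributions are monotone, and under $\nu_w$ the weight $|x|$ is distributed as $w+\mathrm{Bin}(n-w,1/2)$.

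Conditioned on coming from distinct components, $N$ samples from a random $\nu_{w,M}$ are independent samples from $\nu_w$. The condition fails with probability at most $N^2/M$. So telling $\nu_{w,M}$ from $\nu_w$ takes $\Omega(\sqrt M)$ samples.

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:tolerant}]
Both $\nu_w$ and $\mu$ are invariant under permutations of the coordinates, so their distance equals that of their weight distributions. Replacing $w\le n/2$ fair bits by ones, one at a time, shows that this distance is $O(w/\sqrt n)$. It is therefore at most $\alpha$ for $w=\lfloor2c\alpha\sqrt n\rfloor$ and a small constant $c$. We may assume $w\ge1$. For $M=2^{w-1}$, the distribution $\nu_{w,M}$ is supported on at most half of the cube, so it is $1/2$-far from uniform.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:level}]
Let $w=\lfloor t\rfloor$. At least half of the mass of $\nu_w$ lies in $Q=\{x:|x|\le n/2+t\}$. For fixed $T$ and uniform $T'$, both of weight $w$,
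\[
\nu_w\{x:x\succeq T\}=2^{-w}\,\E\,2^{|T\cap T'|}=2^{-w}\sum_{S\subseteq T}\Pr[S\subseteq T']\le2^{-w}(1+w/n)^w\le(3/4)^w .
\]
So for $M=\lfloor(4/3)^w/4\rfloor$, the support of $\nu_{w,M}$ has $\nu_w$-measure at most $1/4$. Hence $\sum_{x\in Q}|\nu_w(x)-\nu_{w,M}(x)|\ge1/4$. A learner with error below $1/8$ distinguishes the two distributions, so it needs $\Omega(\sqrt M)=2^{\Omega(t)}$ samples.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{ACS10} M. Adamaszek, A. Czumaj and C. Sohler. Testing monotone continuous distributions on high-dimensional real cubes. \emph{SODA}, 2010.
\bibitem{Bir87} L. Birg\'e. On the risk of histograms for estimating decreasing densities. \emph{Annals of Statistics} 15(3), 1987.
\bibitem{Bla24} H. Black. Nearly optimal bounds for sample-based testing and learning of $k$-monotone functions. \emph{RANDOM}, 2024. arXiv:2310.12375.
\bibitem{BHST14} E. Blais, J. H{\aa}stad, R. Servedio and L.-Y. Tan. On DNF approximators for monotone Boolean functions. \emph{ICALP}, 2014.
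\bibitem{BLMT23} G. Blanc, J. Lange, A. Malik and L.-Y. Tan. Lifting uniform learners via distributional decomposition. \emph{STOC}, 2023. arXiv:2303.16208.
\bibitem{BT96} N. Bshouty and C. Tamon. On the Fourier spectrum of monotone functions. \emph{Journal of the ACM} 43(4), 1996.
\bibitem{DL01} L. Devroye and G. Lugosi. \emph{Combinatorial Methods in Density Estimation}. Springer, 2001.
\bibitem{Fri98} E. Friedgut. Boolean functions with low average sensitivity depend on few coordinates. \emph{Combinatorica} 18(1), 1998.
\bibitem{KKLMS20} E. Kelman, G. Kindler, N. Lifshitz, D. Minzer and M. Safra. Towards a proof of the Fourier--entropy conjecture? \emph{FOCS}, 2020. arXiv:1911.10579.
\bibitem{PSD26} \emph{Learning Gaussian mixture models using PSD density fitting}. arXiv:2612.38154, 2026.
\bibitem{LB99} J. Li and A. Barron. Mixture density estimation. \emph{NIPS}, 1999.
\bibitem{Mon08} A. Montanari. Estimating random variables from random sparse observations. \emph{European Transactions on Telecommunications} 19(4), 2008.
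\bibitem{OD14} R. O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.
\bibitem{RT12} P. Raghavendra and N. Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. \emph{SODA}, 2012.
\bibitem{RS09} R. Rubinfeld and R. Servedio. Testing monotone high-dimensional distributions. \emph{Random Structures \& Algorithms} 34(1), 2009.
\bibitem{RV20} R. Rubinfeld and A. Vasilyan. Monotone probability distributions over the Boolean cube can be learned with sublinear samples. \emph{ITCS}, 2020. arXiv:2002.03415.
\bibitem{RC21} A. Rudi and C. Ciliberto. PSD representations for effective probability models. \emph{NeurIPS}, 2021. arXiv:2106.16116.
\bibitem{Tal96} M. Talagrand. How much are increasing sets positively correlated? \emph{Combinatorica} 16(2), 1996.
\bibitem{VV11a} G. Valiant and P. Valiant. Estimating the unseen: an $n/\log(n)$-sample estimator for entropy and support size, shown optimal via new CLTs. \emph{STOC}, 2011.
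\bibitem{VV11b} G. Valiant and P. Valiant. The power of linear estimators. \emph{FOCS}, 2011.
\end{thebibliography}

\appendix
\section{Proof of Claim~\ref{claim:cutoff}}\label{app:cutoff}

Let $\theta=e^{-1/d}$ and $\theta_0=\theta^{d/2+r/2}$, and define
\[
w(i)=\Pr\big[\mathrm{Bin}(r,\theta^i)\ge r\theta_0\big].
\]
The function $s\mapsto\theta^s$ is decreasing, and its derivative on $[0,d]$ is at most $-1/(ed)$. So $\theta^i\ge\theta_0+r/(4ed)$ when $i\le d/2+r/4$, and $\theta^i\le\theta_0-r/(4ed)$ when $i>d/2+r$. By Hoeffding's inequality, $1-w(i)$ in the first case and $w(i)$ in the second are at most
\[
\exp\big(-2r\,(r/(4ed))^2\big)=e^{-\Omega(d^{0.7})}\le\zeta .
\]
This proves (a).

Let $T$ be the averaging operator that keeps each coordinate in $L$ with probability $\theta$, resamples it otherwise, and leaves the other coordinates alone. Then $T\chi_S=\theta^{|S\cap L|}\chi_S$, so
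\[
W_L=\sum_{r\theta_0\le j\le r}\binom rjT^j(\mathrm{Id}-T)^{r-j}.
\]
In the supremum norm, $T$ has operator norm at most $1$ and $\mathrm{Id}-T$ has operator norm at most $2$. Hence $W_L$ has operator norm at most $\sum_{j=0}^r\binom rj2^{r-j}=3^r$, which proves (b). \qed

\end{document}
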